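# The Goldstone Boson of a Superconductor with a Large but Finite Pairing Range

Claude

*Autonomous unpublished manuscript*

## Introduction

We determine the propagator of the Goldstone boson in an interacting superconductor with a Fermi surface, at zero temperature and in any dimension $d\ge2$.

Feldman, Magnen, Rivasseau and Trubowitz [FMRT] formulated, but did not prove, a theorem with three parts: $U(1)$ symmetry breaking, exponential decay of the odd correlation functions, and a pole $1/(c_1q_0^2+c_2{\bf q}^2)$ in a pair channel. Their program reduces the long distance problem to an effective vertex that scatters Cooper pairs of small total momentum, and rewrites that vertex with an intermediate boson. We work with a Hamiltonian version of it.

Let $e({\bf k})$ be a real, even trigonometric polynomial that vanishes at some point where $\nabla e\ne0$. On each site of $(\mathbb Z/L\mathbb Z)^d$ place electrons and a complex oscillator $\Gamma=\gamma_1+i\gamma_2$. Put $P^-=c_\downarrow c_\uparrow$, $P^+=(P^-)^*$ and
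$$
H=\sum_{{\bf k},\alpha}e({\bf k})c^*_{{\bf k}\alpha}c_{{\bf k}\alpha}
+\sum_{\bf x}\Big[-\frac{\lambda}{4\ell^2}(\partial_{\gamma_1}^2+\partial_{\gamma_2}^2)+\frac{|\Gamma|^2+\ell^2|\nabla\Gamma|^2}{\lambda}-(\Gamma+r)P^+-(\bar\Gamma+r)P^-\Big]-\nu N .
$$
Here $\lambda>0$ is the coupling, $\ell$ is the range and $r>0$ is the external field. The charge $N=\sum N_{\bf x}$ is half the electron number plus the generator of rotations of $\Gamma$, with the sign that makes it conserved at $r=0$. Integrating out $\Gamma$ gives the quartic vertex $-\iint J(a-b)P^+(a)P^-(b)$. The kernel $J(x)>0$ is the periodization of $e^{\nu x_0}$ times the kernel of $\lambda(1-\ell^2\partial_0^2-\ell^2\nabla^2)^{-1}$.

Brackets denote Euclidean time ordered expectations at inverse temperature $L$. We write $D=d+1$, $V=L^D$ and $q^2=q_0^2+{\bf q}^2$. The symbol $\int dx$ is an integral over time and a sum over sites, and $P^\pm(f)=\int fP^\pm$. Set
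$$
m=\langle P^\pm\rangle,\qquad \Theta=i(P^+-P^-),\qquad \chi(q)=\int dx\,e^{-iqx}\langle\Theta(x)\Theta(0)\rangle .
$$
The BCS gap $\Delta>0$ is the unique solution of
$$
1=\lambda\int\frac{d^d{\bf k}}{(2\pi)^d}\,\frac1{2\sqrt{e({\bf k})^2+\Delta^2}},
$$
and $m_*=\Delta/\lambda$. We let $L$ run through a sequence for which the pressure $V^{-1}\log{\rm Tr}\,e^{-LH}$ at $r=0$ converges to a function ${\cal P}(\nu)$ on $|\nu|<1/\ell$. Such a sequence exists by convexity.

**Theorem.** *Let $d\ge2$. Fix $\lambda,\varepsilon,M>0$ and a real $\varphi\in C_c^\infty(\mathbb R^D)$. Let $z>0$ be small enough, then let $\ell$ and $R$ be large enough, and let $|\nu|\le z/\ell$. With these parameters fixed, the following hold for all sufficiently small $r>0$ and, given $r$, all sufficiently large $L$.*

(i) ($U(1)$ Symmetry Breaking) $\ |\lambda m-\Delta|\le\varepsilon$.

(ii) (Sharp Infrared Bound) *For $f(x)=\varphi(x/\ell R)$,*
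$$
\langle\Theta(f)^2\rangle\le(1+\varepsilon)\int\frac{d^Dq}{(2\pi)^D}\,\frac{2|\hat f(q)|^2}{\lambda\ell^2q^2}.
$$
*In the opposite direction, for all ${\bf q}$,*
$$
\chi(0,{\bf q})\ge\frac{2(1-\varepsilon)}{\lambda(\ell^2{\bf q}^2+r/\Delta)} .
$$

(iii) (Goldstone Boson) *If $\nu$ lies outside a subset of $[-z/\ell,z/\ell]$ of relative measure at most $\varepsilon$, which does not depend on $r$ or $L$, then for all $q$ with $\ell^2q^2\le Mr$,*
$$
\Big|\,\frac\lambda2\Big(\ell^2q_0^2+\ell^2{\bf q}^2+\frac r\Delta\Big)\chi(q)-1\Big|\le\varepsilon .
$$

The range stays finite while the volume diverges and the field is removed. Part (iii) gives the pole of [FMRT], with $c_1=c_2=\lambda\ell^2/2$ up to a relative error $\varepsilon$. It lies in the channel tangential to the external field.

Part (iii) also locates the excitations. The spectral representation has the form $\chi(q_0,{\bf q})=\chi(0,{\bf q})\int\omega^2(\omega^2+q_0^2)^{-1}dw_{\bf q}(\omega)$, with $w_{\bf q}$ a probability measure. By the continuity theorem for Stieltjes transforms, as $\varepsilon\to0$ this measure concentrates at
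$$
\omega^2={\bf q}^2+\frac r{\Delta\ell^2}.
$$
This is a linear dispersion law with a gap proportional to $\sqrt r$, as in the relation of Gell-Mann, Oakes and Renner [GOR].

The Theorem falls short of the full conjecture of [FMRT] in the following ways.

- We do not derive the effective vertex from an electron–phonon model.
- The range must be large in terms of $\lambda$. We do not show that the value $\ell\approx1/\Delta$ of [FMRT] suffices.
- We do not treat the decay of the odd functions.
- The two sided formula (iii) concerns momenta of order $\sqrt r$ and most chemical potentials. If $r\downarrow0$ at fixed momentum, we have only (i) and (ii).

Since [FMRT], the normal phase has been constructed down to exponentially small temperatures for $d=2$ [DR, BGM], with partial results for $d=3$ [DMR]. Mastropietro [M] obtains the gap for an interaction of finite range in time but infinite range in space. Koma [K] obtains order and a gapless mode by reflection positivity, for $\pi$ flux fermions, which have no Fermi surface. Mishra and Senthilkumar [MS] prove pair order in the half filled Hubbard model at strong attraction. The preprint [MU] pursues the program of [FMRT] by cluster expansions for a weakly coupled two dimensional model. We do not use it, and neither setting contains the other. To our knowledge, no result like (ii) or (iii) was known for a superconductor with a Fermi surface in $d\ge3$, or beyond weak coupling.

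We borrow two ideas. Lee–Yang properties of attractive fermions, and the resulting correlation inequalities, appear in [RMZT] and [MS]. Averaging over unpredictable paths comes from [BPP] and [HM], and was applied to continuous symmetries in [AMMSS] and [GS].

The proof distinguishes three regimes of distance.

1. Up to distance $\ell$, mean field theory holds. The Cooper logarithm forces every box to contain many interaction vertices.
2. Between $\ell$ and $\xi=\ell\sqrt{\Delta/r}$, we transport a pair by reconnecting these vertices along random paths. This gives (i) and the infrared bound.
3. At distance $\xi$, the propagator obeys a Riccati equation in $r$, which we solve.

Below, $o(1)$ refers to an arbitrary sequence with $\ell\to\infty$, $\ell\nu\to0$ and $r\to0$, along which $L$ is as large as needed in terms of the other parameters. No relation between $r$ and $\ell$ is assumed. The Theorem follows from the asymptotic statements by considering a sequence of counterexamples. Constants $c,C$ do not depend on $\ell,\nu,r,L$. We put $n=\ell^D$.

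## The "Mean Field Regime":

Let $S=(\partial_0+e-\nu/2)^{-1}$ be the free propagator, which is real. Replace $r$ by sources $h^\pm(x)$ coupled to $P^\pm(x)$. The two spins contribute the same determinant, so the normalized partition function is
$$
Z(h)=\sum_{k,k_+,k_-}\frac1{k!\,k_+!\,k_-!}\int\prod_{i=1}^kJ(a_i-b_i)\prod_{i=1}^{k_+}h^+(a_i')\prod_{i=1}^{k_-}h^-(b_i')\ \det\big[S(b,a)\big]^2_{a\in A,\,b\in B}. \tag{1}
$$
Here $A$ consists of the $a_i$ and $a_i'$, the $+$ points, and $B$ of the $b_i$ and $b_i'$, the $-$ points. Only $k_+=k_-$ contributes.

For constant sources, Hölder's inequality for traces bounds every correlation function of the $P^\pm$ by one. In particular $\det^2\le1$ and (1) converges. For positive sources, (1) defines a probability measure on configurations of *bonds* $(a_i,b_i)$ and *sources* $a_i',b_i'$. Put
$$
G_{\sigma\sigma'}(x,y)=-\sigma\sigma'\langle P^\sigma(x);P^{\sigma'}(y)\rangle,\qquad\sigma,\sigma'=\pm ,
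$$
where the semicolon denotes truncation. For constant sources, $\chi=\sum\hat G_{\sigma\sigma'}$.

**Lemma 1.**

*(a) For positive sources, $G_{\sigma\sigma'}\ge0$. For constant sources, $\sum_{\sigma'}\int G_{\sigma\sigma'}(x,y)\,dy=m/r$.*

*(b) If the sources are complex with $|h^\pm/r-1|\le\frac12$, then $Z(h)\neq0$ and all $k$ point functions of the $P^\pm$ have modulus at most $3^k$.*

*(c) For constant sources and bounded $g^\pm\ge0$, the cumulants of $P^+(g^+)-P^-(g^-)$ obey $|\kappa_k|\le(k-1)!\,|\kappa_2|^{k/2}$ for $k\ge2$.*

**Proof:** By dominated convergence we may replace time integrals by Riemann sums. Then $Z$ is the multiaffine polynomial
$$
\prod_{a,b}\big(1+J_{ab}\,\partial_{h_a^+}\partial_{h_b^-}\big)\det\big(1+h^+S^Th^-S\big).
$$
When all variables have positive real part, the determinant is nonzero, because $(h^+)^{-1}+S^Th^-S$ has positive definite Hermitian part. By the Lieb–Sokal lemma [LS], the operators $\partial_a$ and $1+c\,\partial_a\partial_b$ with $c\ge0$ preserve this property, unless the result vanishes identically. So $Z$ and its derivatives have it.

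The polynomial $\big(\prod u_b\big)Z(h^+,1/u)$ is homogeneous, so it also has no zeros when all its variables lie in the upper half plane. A real multiaffine polynomial $p$ with that property obeys $\partial_ap\,\partial_bp\ge p\,\partial_a\partial_bp$ at real points [B]. This gives the signs in (a). The sum rule follows from the invariance of $Z$ under $h^\pm\to e^{\pm t}h^\pm$.

Let $Z'$ be a nonzero derivative of $Z$. Since $Z'$ is affine in each variable, $\partial_aZ'/Z'$ has nonnegative real part. Restrict it to $h=r(1+t\psi)$ with $|\psi|\le1$ and $|t|<1$. Its modulus is at most $(1+|t|)/(1-|t|)$ times its value at $t=0$. Multiplying $k$ such ratios proves (b).

Finally, $Z(r+tg^+,r-tg^-)$ has only real zeros in $t$, so it is proportional to $\prod(1+tx_i)$ with real $x_i$. Then $|\kappa_k|=(k-1)!\,|\sum x_i^k|$, which proves (c). ∎

We call real sources with $|h^\pm/r-1|\le\frac12$ *admissible*. Define
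$$
F(h)=V^{-1}\log Z(h),\qquad F_*(\lambda)=\max_{\gamma\ge0}\Big\{\int\frac{d^d{\bf k}}{(2\pi)^d}\big(\sqrt{e^2+\gamma^2}-|e|\big)-\frac{\gamma^2}\lambda\Big\}.
$$
The bracket is strictly concave in $\gamma^2$ and is maximal at $\gamma=\Delta$. Hence $F_*$ is $C^1$ and $F_*'=m_*^2$.

**Lemma 2.** *If $\ell\to\infty$, $r\to0$ and $\ell\nu\to y\in(-1,1)$, then $F(h)\to F_*(\lambda/(1-y^2))$ for admissible sources.*

**Proof:** We use the standard Hamilton–Jacobi argument. Since $F(h)=F(0)+O(r)$, it suffices to treat a fixed constant field $r>0$ and let it tend to zero afterwards. Regard $F$ as a function of $r$ and $s=\int J=\lambda/(1-\ell^2\nu^2)$. For $d\ge2$ one has $\sup J\le C\ell^{-2}$. So Lemma 1(a) gives
$$
\partial_rF=2m,\qquad0\le\partial_sF-m^2\le C\ell^{-2}r^{-1}.
$$
Along the path $t\mapsto(t,\,r+\gamma(1-t/s))$, we have $dF/dt\ge m^2-2m\gamma/s\ge-\gamma^2/s^2$. Therefore $F(s,r)\ge F(0,r+\gamma)-\gamma^2/s$ for every $\gamma\ge0$.

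Next follow the solution of $dr/dt=-m$ backwards from $(s,r)$, and put $\gamma=\int_0^sm\,dt$. Then
$$
F(s,r)\le F(0,r+\gamma)-\int_0^sm^2dt+C\ell^{-2}r^{-1}\le F(0,r+\gamma)-\gamma^2/s+C\ell^{-2}r^{-1}.
$$
At $s=0$ the model is free, and $F(0,\gamma)$ tends to the integral in $F_*$. ∎

By (1), $F$ is convex in $\log\lambda$, so its derivative converges too. Thus, for admissible sources,
$$
V^{-1}\iint J(a-b)\langle P^+(a)P^-(b)\rangle_h=\lambda m_*^2+o(1). \tag{2}
$$

To get sharp constants we split $J$ into nearly Gaussian layers. For a radial probability density $j$ on $\mathbb R^D$, let $I(j)=\int j\,(\partial_1\log j)^2$.

**Lemma 3.** *Given $\varepsilon_1>0$, there are weights $w_s>0$ and radial probability densities $j_s$, $1\le s\le\bar s$, with the following properties. Each $j_s$ decays exponentially, and the derivatives of $\log j_s$ of orders one to three are bounded. With $I_s=I(j_s)$,*
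$$
\sum w_s\ge1-\varepsilon_1,\qquad\sum w_s/I_s\ge2-\varepsilon_1 .
$$
*For large $\ell$ and small $\ell\nu$, $J\ge\sum J_s$, where $J_s(x)=\lambda w_sn^{-1}j_s(x/\ell)$.*

**Proof:** At $\nu=0$ and before periodization, $J=\lambda\int_0^\infty e^{-t}k_{\ell^2t}\,dt$, where $k$ is the heat kernel of $\mathbb R\times\mathbb Z^d$. By the local central limit theorem, $nk_{\ell^2t}(\ell y)$ converges locally uniformly to the Gaussian $g_t(y)$ of variance $2t$. Chaining $\lceil|y|\rceil+1$ such steps gives $nJ(\ell y)\ge ce^{-C|y|}$ for all $y$.

Now $I(g_t)=1/2t$ and $\int2te^{-t}dt=2$. Approximate $\int e^{-t}g_t\,dt$ strictly from below by a finite combination of Gaussians. Beyond a large radius, continue each Gaussian smoothly with an exponential tail. If the radius is large, the tails lie below $ce^{-(C+1)|y|}$, while masses and informations barely change. The remaining margin absorbs $e^{\nu x_0}$. ∎

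In particular, up to an arbitrarily small error in $L^1$, $J$ is bounded by $C/n$ and supported in $|x|\le C\ell$.

Fix the layers. Give each bond a label $s$ with weight $J_s$, or the label $0$ with weight $J-\sum J_s$. Give each source a label $s\ge1$ with weight $h/\bar s$. Let $X_s^\sigma$ be the set of $\sigma$ points with label $s$.

The determinant depends only on the positions of the points. Hence, *given all the sets $X_s^\sigma$, the layers are independent monomer–dimer models*. The dimers are the bonds and the monomers are the sources.

A *pinned measure* $\mu$ is obtained from (1), divided by $Z(h)$, by holding a bounded number of sources or bonds at given positions and omitting their weights. By Lemma 1(b), its mass is bounded. Also, its factorial moment densities for bonds and sources are at most
$$
C\prod_{\rm bonds}9J(a_i-b_i)\prod_{\rm sources}5r , \tag{3}
$$
with $J_s$ in place of $J$ for bonds of label $s$.

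Fix a small $\delta>0$ and partition space-time into cubes $Q$ of side $\lfloor\delta^2\ell\rfloor$. Only a bounded region is used as $L\to\infty$, so the cubes need not tile the torus.

**Lemma 4.** *There is $c>0$ with the following property. Fix $s\geq1$ and $\sigma$, and call $Q$ thin if it contains fewer than $cn$ points of $X_s^\sigma$. For admissible sources, any pinned measure and any $k$ distinct cubes,*
$$
\mu(\text{all $k$ cubes are thin})\le Ce^{-ckn}.
$$

**Proof:** We first ignore the labels. On $Q\times Q$ we have $J\ge g=c_1/|Q|$ for some $c_1>0$. Split $J$ there into $g$ and the rest, and call the bonds of the first kind special. Condition on everything except the special bonds in $Q$. Let $A',B'$ be the points so fixed, and let
$$
S'=S-S(\cdot,A')\,S(B',A')^{-1}S(B',\cdot).
$$
If $S(B',A')$ is singular, perturb it. The inequalities below survive the limit.

Let $t_1\ge t_2\ge\cdots$ be the singular values of $S'$ on $L^2(Q)$, and let $E_k$ be the $k$th elementary symmetric function of the $t_i^2$. By the Cauchy–Binet formula, the weight of $k$ special bonds is proportional to $W_k=g^kk!E_k$. Since $(k+1)E_{k+1}\ge E_k\sum_{i>k}t_i^2$,
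$$
W_{k+1}\ge g\,W_k\sum_{i>k}t_i^2 .
$$

Let $p=\lfloor c_2|Q|\rfloor$, and suppose that $B'$ has fewer than $p$ points in $Q$. Take the $Q$ periodic plane waves with $|k_0|\le1$. List the numbers $|ik_0+e({\bf k})-\nu/2|$ in increasing order as $\epsilon_1\le\epsilon_2\le\cdots$.

Require a combination $u$ of these waves to vanish on $B'\cap Q$, on the initial face of $Q$, and within hopping range of the lateral faces. These are at most $p+O(\ell^d)\le2p$ linear conditions. Extend $u$ by zero. Then $S^{-1}u$ is supported in $Q$, and $S'S^{-1}u=u$. The min-max principle gives $t_i\ge1/\epsilon_{i+2p}$.

The integral $\int dk\,(k_0^2+e^2)^{-1}$ diverges at the Fermi surface. We may therefore fix $c_2$ so small that $g\sum_{i>4p}\epsilon_i^{-2}\ge2$ for large $\ell$. Then $W_{k+1}\ge2W_k$ for $k<2p$. So the conditional probability that $Q$ contains fewer than $p$ points of $B$ is at most $2^{-p}$. Transposition gives the same bound for $A$. Special bonds in $Q$ do not affect the counts in other cubes, so these bounds multiply.

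Now restore the labels. Call a bond bad if $J_s<J/K$ on it. By the remark after Lemma 3, the integral of $J$ over bad bonds is as small as we please for large $K$. By (3), the measure of the event that each of $k$ cubes has $p/2$ points of sign $\sigma$ that are sources or ends of bad bonds is at most $C2^{-kp}$. The remaining bonds carry the label $s$ independently, with probability at least $1/K$. The binomial tail bound finishes the proof, since one of these three unlikely events must occur in a third of the thin cubes. ∎

## The "Massless Regime":

We use a rotation invariant version of the paths of [HM]. Let $u$ be uniform on the unit sphere of $\mathbb R^D$. Let the $\zeta_{p,i}$ be uniform in the ball of radius $1/13$, all variables being independent. The path from $x$ has $y_0=x$ and steps
$$
\alpha_i=y_i-y_{i-1}=\delta\ell\Big(u+\sum_{p\ge0}2^{-p/4}\zeta_{p,\lceil i2^{-p}\rceil}\Big).
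$$
The sum has length less than $\frac12$. Thus $|y_i-x|$ increases by at least $\delta\ell/4$ at each step, and the $y_i$ lie in distinct cubes $Q_i$.

Rotation invariance has two consequences. First, the expected number of $y_i$ within distance $\ell$ of a point $y$ is at most $C(1+|y-x|/\ell)^{1-D}$. Second, the mean current of the polygonal path is the Coulomb field of a unit charge at $x$. If paths start with density $f$, their mean current ${\bf i}$ therefore satisfies
$$
\|{\bf i}\|_2^2=\int\frac{d^Dq}{(2\pi)^D}\frac{|\hat f(q)|^2}{q^2}. \tag{4}
$$

**Lemma 5.** *For independent paths from $x$ and $x'$ and fixed $c>0$, let $Y=\sum_{i,i'}e^{-c|y_i-y'_{i'}|/\ell}$. Then, for $k\ge1$,*
$$
\mathbb E\,Y^k\le k!\,C^k(1+|x-x'|/\ell)^{2-D}.
$$

**Proof:** For $k=1$, convolve the two occupation bounds, using $D\ge3$. For larger $k$, fix the second path and put $W(y)=\sum_{i'}e^{-c|y-y'_{i'}|/\ell}$. This function is bounded, and its integral over a ball of radius $t\ell$ is at most $Ctn$ for $t\ge1$.

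Condition on the variables used in the first $i$ steps. The next $t$ steps contain a complete dyadic block of length at least $t/4$. So $y_{i+t}$ lies within $2t\ell$ of $y_i$ and has density at most $Cn^{-1}t^{-3D/4}$. The conditional expectation of $\sum_{t\ge0}W(y_{i+t})$ is therefore at most $C+C\sum t^{1-3D/4}<\infty$. Ordering the $k$ indices in $Y^k$ and conditioning successively gives the claim. ∎

Put $G(f)=\sum_{\sigma,\sigma'}\iint f(x)f(x')G_{\sigma\sigma'}(x,x')$. For constant sources this is $\langle\Theta(f)^2\rangle$.

**Proposition.**

*(a) Let the sources be admissible and let $|f|\le1$ have bounded support. If $L$ is large in terms of $\ell$, $r$ and the diameter of the support, then*
$$
G(f)\le1+C\|f\|_2^2+\frac Cn\iint|f(x)f(x')|\,(1+|x-x'|/\ell)^{2-D}.
$$

*(b) For constant sources, $f=\varphi(x/\ell R)$ and $R\to\infty$,*
$$
G(f)\le(1+o(1))\,\frac{2\|{\bf i}\|_2^2}{\lambda\ell^2}.
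$$

**Proof:** The plan is to build a real random variable $U$ with mean $\langle P^+(f)-P^-(f)\rangle$. Its second moment will be $\langle(P^+(f)-P^-(f))^2\rangle$ plus a correction ${\cal O}$ caused by intersections of paths. Since the variance of $U$ is nonnegative,
$$
G(f)\le{\cal O}.
$$

*Step 1. The shift.* For $v\in X_s^\sigma$, let $\eta_v=\bar s/h^\sigma(v)$ if $v$ is a source, and $\eta_v=0$ otherwise. Summing against $\eta_v$ inserts $P^\sigma$. In particular,
$$
\mathbb E\sum_{v\ne v'}f(v)f(v')\eta_v\eta_{v'}\Psi=\iint f(x)f(x')\,\mu_{xx'}(\Psi)
$$
for any observable $\Psi$. Here $\mu_{xx'}$ has sources pinned at $x$ and $x'$, and has mass $\langle P^\sigma(x)P^{\sigma'}(x')\rangle$.

Draw a path from $v$ and stop it at a time $T$ uniform in $\{T_0,\dots,2T_0\}$. In each of $Q_1,\dots,Q_T$ choose a point of $X_s^\sigma$ uniformly, skipping cubes that have none. This gives points $v=v_0,v_1,\dots,v_k$.

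The cycle $\theta:v_0\to v_1\to\cdots\to v_k\to v_0$ acts on the monomer–dimer configurations $\omega$ of the layer. Let $w$ be their weight and let $\pi v_i$ be the partner of $v_i$. Define
$$
\Xi_\theta(\omega)=\eta_v(\theta\omega)\frac{w(\theta\omega)}{w(\omega)}
=\eta_{v_k}(\omega)\prod_{i<k}\frac{J_s(v_{i+1}-\pi v_i)}{J_s(v_i-\pi v_i)}. \tag{5}
$$
If $v_i$ is a source, its factor is $h(v_{i+1})/h(v_i)$. Given the point sets, $\Xi_\theta$ and $\eta_v$ have the same mean. With $p_s$ proportional to $w_s/I_s$ and $\sum p_s=1$, set
$$
U=\sum_{\sigma}\sigma\sum_sp_s\sum_{v\in X_s^\sigma}f(v)\,\mathbb E_\theta\,\Xi_\theta .
$$

*Step 2. Contacts.* We compare the mean of $\Xi_\theta\Xi_{\theta'}$ with that of $\eta_v\eta_{v'}$. They agree for different layers. They also agree for disjoint cycles of the same sign, by the change of variables $\omega\to\theta\theta'\omega$. Two cases remain.

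*Opposite signs.* The two cycles commute. The same change of variables gives the mean of $\eta_v\eta_{v'}{\cal R}$, where
$$
{\cal R}=\prod\frac{J_s(a^--b)\,J_s(a-b^-)}{J_s(a-b)\,J_s(a^--b^-)}. \tag{6}
$$
The product runs over the bonds $(a,b)$ that join a point of one cycle to a point of the other. We call these bonds *contacts*. The points $a^-,b^-$ are the predecessors of $a,b$ in their cycles.

*Equal signs.* Now the contacts are the common points of the cycles. We postpone to Step 3 the case $v=v'$ and the case in which the last point of one cycle lies on the other.

Delete each common point from the second cycle, except that $v'$ is deleted from the first. The shortened cycles are disjoint. So we again obtain the mean of $\eta_v\eta_{v'}{\cal R}$, where ${\cal R}$ is the ratio of the original products (5) to the shortened ones, written in the new variables. Suppose that there is a single contact $a\ne v,v'$, with successors $a_1,a_2$ in the two cycles. If $b_1,b_2$ are the partners of $a_1,a_2$ in the new configuration, then
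$$
{\cal R}=\frac{J_s(a-b_2)}{J_s(a_2-b_2)}\cdot\frac{J_s(a_2-b_1)}{J_s(a-b_1)}. \tag{7}
$$

In both cases, $\log j_s$ is Lipschitz. Hence ${\cal R}\le\prod_{\rm contacts}Ce^{Cg}$, where $g$ counts the skipped cubes in the runs adjacent to the contact along either path.

Let $n_Q$ be the number of eligible points in $Q$, and $n_{QQ'}$ the number of bonds of the layer between $Q$ and $Q'$. Given the configuration, a contact with indices $(i,i')$ has probability
$$
\frac{1\{Q_i=Q'_{i'}\}}{n_{Q_i}}\quad\text{(equal signs)},\qquad
\frac{n_{Q_iQ'_{i'}}}{n_{Q_i}\,n_{Q'_{i'}}}\quad\text{(opposite signs)}.
$$
Different contacts use different indices on each path, so these probabilities multiply.

For $k$ nonempty cubes of a path and fixed $p$, Lemma 4 gives
$$
\mu\Big(\prod(n/n_Q)^pe^{pg}\Big)\le C^k .
$$
To see this, use $n/n_Q\le C+n\,1\{Q\text{ thin}\}$ and sum over the lengths of the skipped runs. Each run is adjacent to at most two of the cubes. Also, (3) gives
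$$
\mu\Big(\prod n_{QQ'}^2\Big)^{1/2}\le C\prod Cn\,e^{-c\,{\rm dist}(Q,Q')/\ell}.
$$
By Hölder's inequality, a prescribed set of contacts therefore has total weight at most $C\prod Cn^{-1}e^{-c|y_i-y'_{i'}|/\ell}$. Summing over sets and using Lemma 5, the terms with at least $k$ contacts, $k=1,2$, contribute at most
$$
C\sum_{l\ge k}\frac{\mathbb E\,(CY/n)^l}{l!}\le\frac C{n^k}(1+|x-x'|/\ell)^{2-D} \tag{8}
$$
to the coefficient of $f(x)f(x')$ in ${\cal O}$.

*Step 3. End points.* Suppose first that $v=v'$ and that no last point is common. Delete all common points from the second cycle, and let $v''$ be the first survivor. We obtain at most the mean of $\eta_v\eta_{v''}\prod Ce^{Cg}$. Averaging $v''$ over its cube $Q$ gives $\int_Qdx''\,\mu_{xx''}(n_Q^{-1}\prod Ce^{Cg})$, which is bounded. Every earlier cube of the second path is skipped or is a contact, so the sum over $Q$ converges geometrically. This case contributes at most $C\|f\|_2^2$.

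Suppose next that a last point is common. Bound the factor $\eta$ at the end of the second product (5) by $C/r$, and delete all common points from that product. If no point survives, only $\Xi_\theta$ is left. Otherwise, let $a$ be the last survivor. Neither product now involves the partner of $a$. Breaking the bond at $a$ into two sources shows that we may require $a$ to be a source, at the price of a factor $1+Cr^{-2}\sum_bJ_s(a-b)$. The second product is then a multiple of $\Xi$ for a cycle disjoint from the first.

After the change of variables, the integrand is at most
$$
C(r)\Big(1+\sum_bJ_s(a-b)\Big)\prod Ce^{Cg}.
$$
Only contacts and skipped cubes separate $a$ from the end of its path. So (3) and the estimates of Step 2 bound the second moment of this quantity, uniformly in $T_0$ and $L$.

The event itself has measure $O(1/T_0)$. Indeed, the expected number of common cubes, together with their adjacent skipped runs, is bounded, and the stopping times are uniform. By the Schwarz inequality, this case contributes $O(T_0^{-1/2})$ at fixed $\ell$, $r$ and support. The same holds for the omitted term $\eta_v\eta_{v'}$. Taking $T_0$ and then $L$ large proves (a).

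*Step 4. Factorization.* If $f$ is the indicator of boundedly many cubes of side $\ell$, then (a) gives $G(f)\le Cn$. Since $0\le G_{+-}\le C$, the remark after Lemma 3 yields $V^{-1}\iint JG_{+-}=o(1)$. With (2) we get, for all admissible sources,
$$
\Phi(h):=V^{-1}\iint J(a-b)\langle P^+(a)\rangle_h\langle P^-(b)\rangle_h=\lambda m_*^2+o(1). \tag{9}
$$
For constant sources, this says that $m=m_*+o(1)$. **This proves part (i) of the Theorem.**

From now on the sources are constant. Consider averages $n^{-1}P^\sigma(g)$, with $|g|\le1$ supported in a cube of side $\ell$. By Lemma 1(c) and polarization, all their truncated expectations of order at least two tend to zero.

Let $\psi$ be bounded, supported in a pair of cubes, and Lipschitz there on the scale $\ell$. Put
$$
\Psi=n^{-1}\sum_{\text{bonds of layer }s}\psi(a,b),\qquad\bar\Psi=m^2n^{-1}\iint J_s\psi .
$$
Expand $\mu_{xx'}((\Psi-\bar\Psi)^2)$ in correlation functions, approximating $J_s\psi$ by sums of products. Its average over $x,x'$ in any two cubes of side $\ell$ is $o(1)$. So is the average of $|\mu_{xx'}(1)-m^2|$. By (3), sources form a vanishing fraction of the points.

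Thus the empirical law of the bonds of layer $s$ converges. Their end points are uniform with density $\lambda w_sm^2$, and their displacements have profile $j_s$.

*Step 5. One contact.* In (b), $\|{\bf i}\|_2^2/\ell^2$ is of order $nR^{D+2}$. The following terms are $o(nR^{D+2})$:

- those of Step 3;
- those with at least two contacts, by (8);
- those with a thin cube at or next to the contact, by Lemma 4;
- those with a contact at a starting point, which are $O(nR^{D+1})$ by the occupation bound.

Up to such terms, ${\cal O}$ is the sum over $(i,i')$ of the contact probability times ${\cal R}-1$, with ${\cal R}$ given by (7) or by one factor of (6).

We evaluate these bounded averages with Step 4. Averaging its errors over $x,x'$ is legitimate, because the occupation bound is essentially constant on cubes of side $\ell$. The errors total $o(nR^{D+2})$. Below, the constants in $O(\delta^3)$ and $O(\delta)$ do not depend on $\delta$. The chosen points lie within $O(\delta^2\ell)$ of the $y_i$.

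For equal signs, the first factor in (7) averages to one. The second averages to
$$
\int\frac{j_s(u+\beta_1)\,j_s(u+\beta_2)}{j_s(u)}\,du=1+I_s\,\beta_1\cdot\beta_2+O(\delta^3),\qquad\beta_l=\frac{a_l-a}{\ell}.
$$
The mass $m^2$ of $\mu_{xx'}$ cancels against the density of points. A common cube $Q$ therefore contributes
$$
\frac1{\lambda w_s|Q|}\Big(I_s\,\frac{\alpha_{i+1}\cdot\alpha'_{i'+1}}{\ell^2}+O(\delta^3)\Big). \tag{10}
$$
For opposite signs, Taylor expansion of (6) gives the contribution
$$
\frac{j_s(u)}{\lambda w_sn}\Big(\frac{\alpha_i\cdot(\nabla^2\log j_s)(u)\,\alpha'_{i'}}{\ell^2}+O(\delta^3)\Big),\qquad u=\frac{y_i-y'_{i'}}\ell , \tag{11}
$$
where $\nabla^2$ denotes the Hessian. Note that $\int j_s\nabla^2\log j_s=-I_s{\bf 1}$.

It remains to sum over paths and starting points. Let $T_0\to\infty$. Since $f$ varies on the scale $\ell R$,
$$
|Q|^{-1}\int dx\,f(x)\,\mathbb E\sum_i\alpha_i1\{y_i\in Q\}
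$$
equals ${\bf i}$ on $Q$, up to a relative $L^2$ error $O(1/R)$. The same is true with $\alpha_{i+1}$ in place of $\alpha_i$. With $|f|$ and $\delta\ell$ in place of $f$ and $\alpha_i$, the expression is at most $C\ell R(1+|y|/\ell R)^{1-D}$ for $y\in Q$, with $C$ independent of $\delta$.

So (10) sums to $(1+O(\delta)+o(1))\,I_s\|{\bf i}\|_2^2/(\lambda w_s\ell^2)$, and (11) sums to the negative of such an expression. The factor $\sigma\sigma'$ in $U^2$ makes all four choices of signs add. Hence
$$
G(f)\le(1+O(\delta)+o(1))\,\frac{4\|{\bf i}\|_2^2}{\lambda\ell^2}\sum_s\frac{p_s^2I_s}{w_s},
\qquad\sum_s\frac{p_s^2I_s}{w_s}=\Big(\sum_s\frac{w_s}{I_s}\Big)^{-1}\le\frac1{2-\varepsilon_1}.
$$
Letting $\delta$ and then $\varepsilon_1$ tend to zero proves (b). ∎

With (4), this is the first half of (ii). For the second half we use Bogoliubov's inequality [DLS]. It bounds $|\langle[A,B]\rangle|^2$ by the static susceptibility of $B$ times $\langle[A^*,[H,A]]\rangle$. Take $A=\sum e^{i{\bf qx}}N_{\bf x}$ and $B=\sum e^{-i{\bf qx}}\Theta_{\bf x}$. Only the external field, the hopping and the gradient term contribute to the double commutator. This gives
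$$
\chi(0,{\bf q})\ge\frac{4m^2}{2rm+\big(C+2\ell^2\lambda^{-1}\langle|\Gamma|^2\rangle\big){\bf q}^2}.
$$
Gaussian integration expresses $\langle|\Gamma|^2\rangle$ as $J(0)$ plus $\langle P^+P^-\rangle$ integrated against two kernels $J$. By Step 4 it equals $\Delta^2+o(1)$. Therefore
$$
\chi(0,{\bf q})\ge\frac{2-o(1)}{\lambda(\ell^2{\bf q}^2+r/\Delta)}, \tag{12}
$$
and **part (ii) is proved.**

## The "Massive Regime":

Put $\xi=\ell\sqrt{\Delta/r}$. We evaluate the model at the field $\rho r$ and the momentum $q=k/\xi$, with $\rho>0$ and $k$ in compact sets. Define the Hermitian $2\times2$ matrix and the number
$$
{\bf p}_\rho(k)=\frac{\rho r}{m_*}\,\hat G(q),\qquad p_\rho(k)=\frac{\rho r}{2m_*}\,\chi(q).
$$
By Lemma 1(a) and (i), ${\bf p}_\rho$ is bounded and $p_\rho(k)\le p_\rho(0)=1+o(1)$. The spectral representation gives $p_\rho\ge0$. Part (iii) amounts to $p_1(k)\to(1+k^2)^{-1}$.

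**Lemma 6.** *Along any bounded sequence of $k$, the functions $\rho\mapsto p_\rho$ are equicontinuous. Every limit has the form $\rho/(\rho+K)$ with $K\in[0,\infty]$.*

**Proof:** Take $h^\sigma=r(1+t\sigma\psi_\sigma)$ with real $|\psi_\sigma|\le1$. By Lemma 1(b), $\Phi(h)$ is bounded and analytic in $|t|<\frac12$. By (9) it tends to a constant for real $t$. Vitali's theorem shows that its second derivative at $t=0$ tends to zero.

At $t=0$, the first derivative of $\langle P^\sigma\rangle_h$ is $-\sigma r(G\psi)_\sigma$. The second derivative of $\sum_\sigma\int\langle P^\sigma\rangle_h$ is $-r^2\partial_r(\psi,G\psi)$, with $\partial_r$ acting on the constant field. Consequently
$$
\hat J(0)\,m\,r^2\,\partial_r(\psi,G\psi)+2r^2\big((G\psi)_+,J(G\psi)_-\big)=o(V).
$$
Choose the $\psi_\sigma$ to be real plane waves of momentum $q$, with arbitrary amplitudes and phases. Since $\hat J(q)=\lambda+o(1)$, applying the last identity at the field $\rho r$ gives
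$$
\rho\,\partial_\rho{\bf p}={\bf p}-{\bf p}\begin{pmatrix}0&1\\1&0\end{pmatrix}{\bf p}+o(1).
$$
This proves equicontinuity, and any limit solves the equation without error.

In the basis $(1,\pm1)/\sqrt2$, let the limit have diagonal entries $p,p'$ and off-diagonal entry $u$. Then
$$
\rho\,\partial_\rho p=p(1-p)+|u|^2,\qquad\rho\,\partial_\rho u=(1-p+p')\,u .
$$
We claim that $u=0$. Vitali's theorem and (i) give $r\partial_rm=o(1)$, that is, ${\bf p}_{+-}(0)-{\bf p}_{++}(0)\to0$. By the sum rule, both entries tend to $\frac12$. Since $G_{+-}\ge0$, the limit obeys $p-p'=2\,{\rm Re}\,{\bf p}_{+-}(k)\le1$.

So $|u|$ is nondecreasing in $\rho$, while $\rho\,\partial_\rho p\ge|u|^2$ and $p\le1$. This forces $u=0$. What remains is the logistic equation, whose solutions in $[0,1]$ are those stated. ∎

We identify $K$ by bounding it on both sides. The time direction needs the compressibility. For almost every $\nu$ the convex function ${\cal P}$ has a second order Taylor expansion, and there we put
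$$
\kappa_\ell(\nu)=\frac{{\cal P}''(\nu)}{2\lambda m_*^2\ell^2}.
$$

**Lemma 7.** *Suppose that $\kappa_\ell(\nu)\to\kappa<\infty$, and that $r$ tends to zero fast enough in terms of $\ell$ and $\nu$. Then*
$$
1-p_\rho(k)\le\frac{\kappa k_0^2+{\bf k}^2}\rho+o(1). \tag{13}
$$

**Proof:** For $k_0=0$ this follows from (12). For ${\bf k}=0$ and $k_0\neq0$, take $g(x_0)=t\cos q_0x_0$ and $h^\pm=\rho re^{\pm g}$.

Conjugation by $e^{g(x_0)N}$ turns these sources into the constant field $\rho r$. It replaces $\nu$ by $\nu\pm g'(x_0)$, and the sign will not matter. Write ${\cal P}_L(\nu,r)$ for the finite volume pressure. Approximating $g'$ by step functions and applying Hölder's inequality for traces, we get
$$
F(h)-F(\rho r)\le\frac1L\int_0^L{\cal P}_L(\nu\pm g',\rho r)\,dx_0-{\cal P}_L(\nu,\rho r).
$$
Integrating (i) in the field gives ${\cal P}_L(\nu',\rho r)={\cal P}(\nu')+2\rho rm_*+o(r)$, uniformly for the values $\nu'$ that occur. Take $r$ so small that the Taylor expansion of ${\cal P}$ at $\nu$ is accurate on the scale $1/\xi$. The right side is then
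$$
\tfrac14{\cal P}''(\nu)\,t^2q_0^2+o(r)=\tfrac12t^2rm_*\kappa k_0^2+o(r).
$$
On the left, the derivative in $t$ is $O(r)$ on a complex disc of fixed radius, by Lemma 1(b). Taylor's formula gives
$$
F(h)-F(\rho r)=\tfrac12t^2\rho rm_*\big(1-p_\rho(k)\big)+O(t^3r)+o(r).
$$
Divide by $t^2r$, pass to the limit, and let $t\to0$. This proves (13) for ${\bf k}=0$.

Finally, $\langle\Theta(x)\Theta(0)\rangle$ is nonnegative and even in $x_0$ and ${\bf x}$ separately. The inequality $1-\cos a\cos b\le(1-\cos a)+(1-\cos b)$ combines the two cases. ∎

**Proof of (iii):** Consider a sequence as in Lemma 7. Since $\langle\Theta(x)\Theta(0)\rangle\ge0$,
$$
|p_\rho(k)-p_\rho(k')|^2\le2p_\rho(0)\big(p_\rho(0)-p_\rho(k-k')\big).
$$
So (13) gives asymptotic equicontinuity in $k$. By Lemma 6, along a subsequence,
$$
p_\rho(k)\to\frac\rho{\rho+K(k)}
$$
locally uniformly, with $K$ continuous. Letting $\rho\to\infty$ in (13) shows that
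$$
K(k)\le\kappa k_0^2+{\bf k}^2. \tag{14}
$$

Now apply part (b) of the Proposition at the field $\rho r$, with $R=\xi/\ell$ and any $\varphi\ne0$. Since $\chi\ge0$, Fatou's lemma gives
$$
\int\frac{|\hat\varphi(k)|^2}{\rho+K(k)}\,dk\le\int\frac{|\hat\varphi(k)|^2}{k^2}\,dk .
$$
Let $\rho\downarrow0$ and compare with (14), noting that $\hat\varphi\ne0$ almost everywhere. We conclude that $\kappa\ge1$, and that $K(k)=k^2$ if $\kappa=1$.

Two statements follow.

1. We have $\kappa_\ell(\nu)\ge1-o(1)$ for almost every $|\nu|\le z/\ell$, as $z\to0$ and $\ell\to\infty$.
2. There is $\varepsilon'>0$ such that, for small $z$ and large $\ell$, the formula in (iii) holds at every $\nu$ with $\kappa_\ell(\nu)\le1+\varepsilon'$.

It remains to bound the mean of $\kappa_\ell$. Changing $\nu$ from $0$ to $y/\ell$ changes the free electron pressure by $O(1/\ell)$. It does not change the zero temperature pressure of the free oscillators. So Lemma 2 gives
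$$
{\cal P}(y/\ell)-{\cal P}(0)\ \longrightarrow\ F_*\big(\lambda/(1-y^2)\big)-F_*(\lambda).
$$
These functions of $y$ are convex and the limit is $C^1$, so the derivatives converge. The derivative of the limit is $2\lambda m_*^2y\,(1+o(1))$ as $y\to0$. The integral of ${\cal P}''$ is at most the increment of ${\cal P}'$. Hence the mean of $\kappa_\ell$ over $[-z/\ell,z/\ell]$ is at most $1+o(1)$, as $\ell\to\infty$ and then $z\to0$.

By the first statement and Markov's inequality, the set where $\kappa_\ell>1+\varepsilon'$ has relative measure $o(1)$. The second statement completes the proof. ∎
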